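# Ricci curvature at the critical exponent: heat kernels, volume growth and volume convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the basic theory of lower Ricci bounds to the scale-invariant condition $\mathrm{Ric}_-\in L^{n/2}$. On a noncollapsed manifold, smallness of this norm implies an almost sharp Bishop inequality, the Poincaré inequality and two-sided Gaussian heat kernel bounds. Under a Sobolev inequality, an arbitrary bound on the norm implies uniform Euclidean volume growth, volume convergence and rectifiability of limits. In dimension two we obtain global heat kernel bounds on noncollapsed surfaces of bounded integral curvature without a Dynkin condition.

## 1. Introduction

Throughout, $(M,g)$ is a complete connected smooth manifold of dimension $n\ge2$, with volume measure $\mu$ and heat kernel $H_t$. We write $|E|=\mu(E)$ and $\Delta=\operatorname{div}\nabla$, and $\omega_n$ is the volume of the Euclidean unit ball. Let $V=\mathrm{Ric}_-$ be the least nonnegative function with $\mathrm{Ric}\ge -Vg$, and put
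$$\nu(E)=\int_E V^{n/2}\,d\mu .$$
The measure $\nu$ is invariant under scaling. For $n=2$ it is the negative part of the curvature measure.

For $n\ge3$ we say that $\mathrm{Sob}(A)$ holds on an open set $\Omega$ if
$$\|f\|_{2n/(n-2)}^2\le A\int|\nabla f|^2\,d\mu\qquad\text{for all } f\in C_c^\infty(\Omega).$$
This implies $|B(x,s)|\ge v(n,A)s^n$ whenever $B(x,s)\subset\Omega$ [SC].

### Previous results

Boldt, Güneysu and Marot [BGM] proved local doubling and Poincaré inequalities on surfaces with locally bounded integral curvature (BIC surfaces). For uniform estimates they assume that the negative curvature lies in the Dynkin class. This leaves the question of what the curvature integral itself controls, in dimension two and higher.

*Subcritical conditions.* For $V$ small in $L^p$ with $p>n/2$, volume comparison, heat kernel bounds and convergence theory are well developed; see Gallot [Ga], Petersen–Wei [PW], Dai–Wei–Zhang [DWZ] and Ketterer [Ke]. Kato and Dynkin bounds are treated by Carron [C2] and Carron–Mondello–Tewodrose [CMT], and on tamed spaces by Braun–Rigoni–Rose–Tewodrose [BRRT]. The arguments of [BGM, CMT, BRRT] use a *bounded* conformal factor, which a bound on $\nu$ does not provide.

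*The critical exponent, $n\ge3$.* Without noncollapsing, the subcritical estimates fail at $p=n/2$ (Aubry [Au]). Carron [C3] proved $|B(x,r)|\le Cr^n(\log r)^{n/2-1}$ for large $r$ when $V\in L^{n/2}\cap L^p$ for some $p>n/2$, and showed that the logarithm is needed. Under a Sobolev inequality he obtained Euclidean growth when $V\in L^{p_-}\cap L^{p_+}$ with $p_-<n/2<p_+$, with a constant that depends on the manifold.

Other critical results assume control of the full curvature tensor [TV, LL] or work in a fixed conformal class [ACT]. Recently Carron [C4] showed that a 3-manifold with a Sobolev inequality and small $\nu(M)$ is diffeomorphic to $\mathbb R^3$.

### New results

**Theorem A (small curvature).** Let $n\ge2$. There is $P=P(n)$, and for all $v,\eta>0$ there is $\varepsilon=\varepsilon(n,v,\eta)\in(0,1)$, with the following property. Suppose that
$$|B(x,s)|\ge vs^n\quad\text{for } x\in B(p,2r),\ s\le r,\qquad\text{and}\qquad \nu(B(p,2r))\le\varepsilon .$$
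Then for $x\in B(p,r)$, $s\le\varepsilon r$ and $f\in H^1_{\rm loc}$,
$$|B(x,s)|\le(1+\eta)\,\omega_ns^n,\qquad \inf_{c\in\mathbb R}\int_{B(x,s)}|f-c|^2\,d\mu\le Ps^2\int_{B(x,2s)}|\nabla f|^2\,d\mu. \tag{1}$$

If the hypotheses hold for every $p$, then by [SC] there is $C=C(n,v)$ such that
$$C^{-1}t^{-n/2}e^{-Cd(x,y)^2/t}\le H_t(x,y)\le Ct^{-n/2}e^{-d(x,y)^2/(Ct)} \tag{2}$$
for $t\le r^2$. If $M$ is noncollapsed at all scales and $\nu(M)\le\varepsilon$, then (1) and (2) hold at all scales.

**Theorem B (arbitrary curvature).** Let $n\ge3$. If $\mathrm{Sob}(A)$ holds on $B(p,2r)$ and $\nu(B(p,2r))\le\Lambda$, then
$$|B(p,s)|\le C(n,A,\Lambda)\,s^n\qquad\text{for all } s\le r.$$

**Theorem C (volume convergence).** Let $(M_i,g_i,p_i)$ be a sequence of pointed $n$-manifolds with their Riemannian measures. Convergence is in the pointed measured Gromov–Hausdorff sense.

1. Let $n\ge2$. Suppose that $|B(x,s)|\ge vs^n$ for all $x$ and all $s\le1$, and that $\nu_i(B(p_i,R))\to0$ for every $R$. Then a subsequence converges to an $\mathrm{RCD}(0,n)$ space $(X,d,\mathcal H^n)$.
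2. Let $n\ge3$. Suppose that every unit ball satisfies $\mathrm{Sob}(A)$ and has $\nu_i$-measure at most $\Lambda$. Then a subsequence converges to an $n$-rectifiable space $(X,d,\mathcal H^n)$. Outside a countable set, every tangent cone, with its measure $\mathcal H^n$, is $\mathrm{RCD}(0,n)$. At almost every point the only tangent cone is $\mathbb R^n$.

**Corollary D.** Let $n\ge3$, and suppose that $\mathrm{Sob}(A)$ holds on $M$ and $\nu(M)<\infty$. Then $C^{-1}r^n\le|B(x,r)|\le Cr^n$ for all $x$ and $r$, with $C=C(n,A,\nu(M))$. Moreover, (2) holds for all $t>0$ with some constant if and only if $M$ has one end.

**Corollary E.** For every $v>0$ there is $\varepsilon>0$ with the following property. Let $\Sigma$ be a complete BIC surface without cusps, with curvature measure $\omega$, and let $r\in(0,\infty]$. Suppose that $|B(x,s)|\ge vs^2$ and $\omega^-(B(x,r))\le\varepsilon$ for all $x$ and all $s<r$. Then (2) holds for $t<r^2$, with $C=C(v)$.

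Corollary E allows $\omega^-$ to have atoms, which no Dynkin measure has. Unlike the Dynkin theorem of [BGM], it assumes noncollapsing.

There is also a topological application. The gap theorem of [LL], as stated in the introduction of [C4], says that $\mathrm{Sob}(A)$, the bound $|B(x,r)|\le v_0r^n$ and $\int|\mathrm{Rm}|^{n/2}\le\varepsilon(n,A,v_0)$ force $M$ to be diffeomorphic to $\mathbb R^n$. By Theorem B, the volume hypothesis can be deleted.

**Remarks.** The manifold $\mathbb R^n\#\mathbb R^n$ shows that smallness is needed in Theorem A.

For $n\ge3$, our hypotheses give neither a Kato bound nor almost monotonicity of volume ratios. Consider $d\rho^2+\rho^2a(\log\rho)^2g_{S^{n-1}}$, where $a=1$ near $-\infty$ and then oscillates ever more slowly between $1/2$ and $1$. Here
$$c\,(a'+a'')_+\le\rho^2V\le C(|a'|+|a''|).$$
So $\nu(M)$ can be arbitrarily small, while the Green potential of $V$ is infinite and the volume ratio oscillates by a fixed factor.

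Our constants come from compactness arguments. We do not know whether noncollapsing can replace $\mathrm{Sob}(A)$ in Theorem B.

**Method.** We remove the negative curvature by a time change, as in [CMT, BGM, C4]. The conformal factor has no uniform bound, but it is large only on a set of small $\frac12$-dimensional content, so it barely changes distances. This mechanism is familiar from Cartan's lemma and Reshetnyak's theory of surfaces.

An integrality argument, in the spirit of Allard's compactness theorem, replaces volume monotonicity. For Theorem B we show that volume ratios decrease by a definite amount except along closed necks. We then count the necks with one-forms, an idea related to [C1, TV].

## 2. Standard tools

We write $\mathrm{Ric}_N$ for the Bakry–Émery tensor of a weighted manifold.

**(F1) Time change** [CMT, Lemma 2.2]. Put $g_h=e^{2h}g$ and $\mu_h=e^{2h}\mu$. This weighted manifold has the same Dirichlet integral as $(g,\mu)$, and its Laplacian is $\Delta_h=e^{-2h}\Delta$. For $q>0$,
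$$\mathrm{Ric}_{n+q}\ge e^{-2h}\big(-V-\Delta h-c_q|\nabla h|^2\big)\,g_h,\qquad c_q=\frac{(n-2)(n+q-2)}{q}.$$

**(F2) Comparison.** A lower bound on $\mathrm{Ric}_N$ gives the Laplacian and Jacobian comparisons along minimizing geodesics [Q]. On complete weighted manifolds it also gives local Sobolev inequalities, and cutoff functions with bounded gradient and Laplacian [SC; MN, Lemma 3.1]. In the complete case, if $\mathrm{Ric}_{n+1}\ge-s^{-2}$, then balls of radius $s$ satisfy the Neumann Poincaré inequality with constant $P_0(n)s^2$.

Fix $P=4P_0$. Given $v$, call a point $x$ **$\sigma$-regular** if, for all $s\le\sigma$, we have $|B(x,s)|\ge vs^n$ and (1) holds with $\eta=\frac12$.

**(F3) Consequences of regularity** [SC, St]. If all points within distance $\sigma$ of $x$ or $y$ are $\sigma$-regular, then
$$H_t(x,y)\le C\min(t,1)^{-n/2}e^{-d(x,y)^2/(Ct)}\qquad(t>0).$$
If also $s=d(x,y)\le\sigma/10$, the usual telescoping argument gives Morrey's inequality
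$$|f(x)-f(y)|\le Cs^{1/2}\|\nabla f\|_{L^{2n}(B(x,4s))}. \tag{3}$$

**(F4) RCD spaces.** Pointed $\mathrm{RCD}(K,N)$ spaces whose unit balls have measure bounded above and below form a compact class. The condition is stable, also as $K$ and $N$ converge [GMS].

Up to a null set, such a space $(X,d,m)$ is a countable union of sets bi-Lipschitz to subsets of $\mathbb R^k$, $k\le N$, on which $m=\theta\mathcal H^k$. At almost every point of such a set, $(X,d/r,m/r^k,x)\to(\mathbb R^k,\theta(x)\mathcal L^k)$ as $r\to0$ [MN, AHT].

If complete weighted manifolds with $\mathrm{Ric}_{n+1}\ge-o(1)$ converge to $(\mathbb R^n,\theta\mathcal L^n)$, there are harmonic maps $u_i:B(x_i,5)\to\mathbb R^n$ with uniformly bounded gradients which converge to the identity and satisfy
$$\int|\mathrm{Hess}\,u_i|^2+\sum_{a,b}\int|\langle\nabla u_i^a,\nabla u_i^b\rangle-\delta_{ab}|\to0 .$$
See [BPS, Proposition 3.9 and its proof].

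**(F5) Cwikel–Lieb–Rozenblum bound.** Assume $\mathrm{Sob}(A)$ on $\Omega$. Suppose that every nonzero element of a linear space of compactly supported $H^1$ one-forms on $\Omega$ satisfies $\int|\nabla\alpha|^2<2\int V|\alpha|^2$. Then the space has dimension at most $C(n)A^{n/2}\nu(\Omega)$. Indeed, the Sobolev and Kato inequalities bound the Dirichlet heat kernel of $\nabla^*\nabla$ by $C(A/t)^{n/2}$, so the abstract CLR inequality applies [Fr]; see also [C1].

## 3. An unbounded time change

For a function $h$ on an open set $U$, let $d_h$ and $B_h$ denote the length distance and the balls of $(U,g_h)$. If $h\ge0$, then $d_h\ge d$.

**Proposition 1.** Given $n$, $v$, $D>0$, $\sigma\in(0,1)$ and $\eta\in(0,\frac1{2n}]$, there is $\varepsilon>0$ with the following property. Let $U$ be a relatively compact open set with $|U|\le D$ and $\nu(U)\le\varepsilon$. Suppose that every point within distance $\sigma$ of $U$ is $\sigma$-regular. Then there is a smooth $h\ge0$ on $U$ such that:

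- **(a)** $-\Delta h-(n-2)\eta^{-1}|\nabla h|^2\ge V-\eta e^{2h}$;
- **(b)** $\int_U(e^{2nh}-1)\,d\mu\le\eta$;
- **(c)** if a curve $\gamma$ from $x$ to $y$ has length $\ell\le D$ and its $\sigma$-neighborhood lies in $U$, then $d_h(x,y)\le\ell+\eta$.

In particular, by (F1), $(U,g_h,\mu_h)$ has $\mathrm{Ric}_{n+2n\eta}\ge-\eta$.

*Proof.* Constants depend on $n,v,D,\sigma,\eta$. Choose a smooth bounded $\tilde V\ge V$ on $U$ with $\int_U\tilde V^{n/2}\le2\varepsilon$, and extend it by zero. The measure $\pi=(2\varepsilon)^{-1}\tilde V^{n/2}\mu$ has mass at most one. On $U$ define the bounded function
$$F(x)=1+\sup_{s>0}s^{-1/2}\pi(B(x,s)).$$
By Vitali's lemma, for each $t>0$ there is a covering
$$\{F>1+t\}\subset\bigcup_jB(x_j,5s_j),\qquad x_j\in U,\qquad\sum_js_j^{1/2}\le1/t. \tag{4}$$
We have $|U\cap B(x,s)|\le Cs^n$ for all $x\in U$ and $s>0$. Hence $|\{F>1+t\}|\le Ct^{-2n}$. Splitting the layer-cake integral at $t=s^{-1/2}$ gives
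$$\int_{U\cap B(x,s)}F^a\le Cs^{n-a/2},\qquad\int_UF^a\le C\qquad(0<a\le1,\ s\le1). \tag{5}$$

Let $G=(\eta-\Delta)^{-1}$ on $M$. Integrating the heat kernel bound in (F3), we find for $w\ge0$ vanishing outside $U$, and $x\in U$,
$$Gw(x)\le C\int w+C\sum_{s}s^{2-n}\int_{B(x,s)}w,$$
where $s$ runs over $1,\frac12,\frac14,\dots$. Also $\pi(B(x,s))\le\min(1,F(x)s^{1/2})$.

*The case $n=2$.* Put $h=G\tilde V$. Then $-\Delta h=\tilde V-\eta h$, which gives (a), and $h\le C\varepsilon(1+\log F)$.

*The case $n\ge3$.* Put $Tw=G(\tilde Vw)$. Hölder's inequality and (5) with $a=1/(n-2)$ give
$$T(F^{1/n})(x)\le C\varepsilon^{2/n}\Big(1+\sum_s\min(1,F(x)s^{1/2})^{2/n}s^{-1/(2n)}\Big)\le C_1\varepsilon^{2/n}F(x)^{1/n}.$$
For the last step, split the sum at $s=F(x)^{-2}$ into two geometric series.

Let $\lambda=(2C_1\varepsilon^{2/n})^{-1}$ and $u=\sum_{k\ge0}(\lambda T)^k1$. Then $1\le u\le2F^{1/n}$ and $(\eta-\Delta)(u-1)=\lambda\tilde Vu$ on $U$. So $u$ is smooth, and $h=\lambda^{-1}\log u$ satisfies
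$$-\Delta h-\lambda|\nabla h|^2=\tilde V-\frac{\eta(u-1)}{\lambda u}.$$
This gives (a) for small $\varepsilon$.

In both cases $e^h\le(eF)^\tau$, where $\tau\to0$ as $\varepsilon\to0$. The distribution bound for $F$ gives (b).

For (c), let $f=d_h(x,\cdot)$, so that $|\nabla f|\le e^h$. Take $t$ large in (4). By (3) and (b), the oscillation of $f$ on any ball $B(x_j,5s_j)$ meeting $\gamma$ is at most $Cs_j^{1/2}$. On the rest of $\gamma$ we have $e^h\le(e(1+t))^\tau$. The set $f(\gamma)$ contains the interval $[0,d_h(x,y)]$. Estimating its Lebesgue measure gives
$$d_h(x,y)\le(e(1+t))^\tau\ell+C/t .$$
Choose first $t$ large and then $\varepsilon$ small. ∎

**Lemma 2.** In Proposition 1, suppose that $B(p,3R)\subset U$ and $\eta R^2\le1$. Then $(B_h(p,R),g_h,\mu_h)$ is an open subset of a complete weighted manifold $\hat M$ with
$$\mathrm{Ric}_{n+q}\ge-\eta-\frac{C(n)}{qR^2}\qquad\text{for all } q\in[2n\eta,1].$$

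*Proof.* By Laplacian comparison, a suitable nonincreasing function $\varphi_0$ of $d_h(p,\cdot)$ equals $1$ on $B_h(p,R)$, vanishes outside $B_h(p,2R)$, and satisfies, in the sense of distributions,
$$|\nabla\varphi_0|_h\le C/R,\qquad\Delta_h\varphi_0\ge-C/R^2 .$$
Embed a neighborhood of its support in a closed weighted manifold and apply the heat semigroup for a very short time. Then compose with a smooth nondecreasing function equal to $0$ below $\frac13$ and to $1$ above $\frac23$. This gives a smooth $\varphi$ with the same properties.

Let $\hat M$ be the component of $\{\varphi>0\}$ containing $p$, with the time change $\hat h=h-\log\varphi$. It is complete, because $\log\varphi$ is proper and Lipschitz for $g_{\hat h}$. Since $2c_q\le(n-2)/\eta$, (F1) and (a) bound its curvature below by
$$-\eta+\varphi\Delta_h\varphi-(1+2c_q)|\nabla\varphi|_h^2 .$$
This is at least the stated bound. ∎

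## 4. Small curvature

**Proposition 3.** Let $R_i\to\infty$. Suppose that all points of $B(p_i,R_i)\subset M_i$ are $\sigma$-regular and that $\nu_i(B(p_i,R_i))\to0$. Then a subsequence converges to an $\mathrm{RCD}(0,n)$ space $(X,d,\mathcal H^n)$. For any $K>1$ and $\eta>0$, and all large $i$ in this subsequence, (1) holds at $p_i$ for every $s\in[1/K,K]$.

*Proof.* **The limit.** Local doubling bounds $|B(p_i,R)|$ for each fixed $R$. After slowing the growth of $R_i$, we may apply Proposition 1 on $B(p_i,3R_i)$, with parameters $\eta_i$ such that $\eta_iR_i^2\to0$. Lemma 2, with $q_i\to0$ slowly, gives complete spaces $\hat M_i$ with $\mathrm{Ric}_{n+o(1)}\ge-o(1)$.

On balls of fixed radius, $d\le d_h\le d+\eta_i$, and $\mu_h-\mu\to0$ in total variation. So a subsequence of $M_i$ and of $\hat M_i$ has a common limit $(X,d,m)$, which is $\mathrm{RCD}(0,n)$.

**The Poincaré inequality.** For $s\in[1/K,K]$ and large $i$,
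$$B(p_i,s)\subset B_h(p_i,2s)\subset B(p_i,2s).$$
Apply (F2) to the middle ball. Since $\mu\le\mu_h$ and the Dirichlet integrals agree, we get the second inequality in (1) with constant $4P_0=P$.

**The measure.** For $s\le\sigma$ we have $vs^n\le m(B(x,s))\le\frac32\omega_ns^n$. By (F4), $m=\theta\mathcal H^n$ with $0<\theta\le\frac32$, and at almost every $x$ the tangent is $(\mathbb R^n,\theta(x)\mathcal L^n)$. We show that $\theta=\theta(x)$ is an integer.

Rescale around points $x_i\to x$ by factors tending to infinity slowly. The rescaled $\hat M_i$ converge to $(\mathbb R^n,\theta\mathcal L^n)$, and we still have $\int(e^{2nh}-1)\,d\mu\to0$. Take the maps $u=u_i$ of (F4), restricted to $B_h(x_i,4)$. Put
$$\xi=du^1\wedge\dots\wedge du^n,\qquad J=|\xi|_{g_h}.$$
In the rest of this step we integrate against the Riemannian volume $e^{nh}\mu$ of $g_h$. By (F4), (b) and Cauchy–Schwarz, $J$ is bounded, $\int|J-1|\to0$ and $\int|\nabla\xi|\to0$.

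For $y$ in the unit ball $\mathbb B\subset\mathbb R^n$, define
$$N_i(y)=\#u^{-1}(y),\qquad\tilde N_i(y)=\sum_{z\in u^{-1}(y)}J(z).$$
By the area formula,
$$\int_{\mathbb B}N_i\to\theta\omega_n,\qquad\int_{\mathbb B}|\tilde N_i-N_i|\le\int|J-1|J\to0 .$$

For large $i$ we have $u^{-1}(\mathbb B)\subset B_h(x_i,2)$. So for $Y\in C_c^\infty(\mathbb B,\mathbb R^n)$ the form $\beta=u^*(\iota_Y\,dy^1\wedge\dots\wedge dy^n)$ has compact support, and $d\beta=((\operatorname{div}Y)\circ u)\,\xi$. Hence
$$\Big|\int_{\mathbb B}\tilde N_i\operatorname{div}Y\Big|=\Big|\int\langle d\beta,\xi\rangle\Big|=\Big|\int\langle\beta,d^*\xi\rangle\Big|\le C\|Y\|_\infty\int|\nabla\xi| .$$
Thus the total variation of $\tilde N_i$ tends to zero. The Poincaré inequality for BV functions gives $\tilde N_i\to\theta$ in $L^1(\mathbb B)$, and so $N_i\to\theta$ in $L^1(\mathbb B)$. Since $N_i$ is integer valued, $\theta$ is an integer.

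Therefore $\theta=1$ almost everywhere and $m=\mathcal H^n$. The Bishop–Gromov inequality on $X$ gives $m(B(x,s))\le\omega_ns^n$ for almost every $x$, and hence for every $x$. The first inequality in (1) follows. ∎

**Proof of Theorem A.** Take $r=1$. We first claim that, for some $\varepsilon_0(n,v)$, the hypotheses with $\varepsilon\le\varepsilon_0$ make every point of $B(p,1)$ $\varepsilon_0$-regular.

For $x\in B(p,2)$ let $\rho(x)=\sup\{\sigma\le1:x\text{ is }\sigma\text{-regular}\}$. By smoothness, $\inf\rho>0$. If the claim fails, there are manifolds with $\nu_i(B(p_i,2))\to0$ and points $x\in B(p_i,1)$ with $\rho(x)<i^{-2}$.

Whenever $B(x,i\rho(x))$ contains a point where $\rho<\rho(x)/2$, replace $x$ by that point. This process stops at some $x_i$, after a total displacement of at most $2/i$. Rescale so that $\rho(x_i)=1$. All points of $B(x_i,i)$ are now $\frac14$-regular. By Proposition 3, $x_i$ is $2$-regular for some large $i$. This contradiction proves the claim.

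It remains to replace $\frac32$ by $1+\eta$. If this is impossible, there are counterexamples $B(x_i,s_i)$ with $s_i\le\varepsilon_i\to0$. By the claim, applied with center $x_i$ and $r=\frac14$, all points of $B(x_i,\frac14)$ are $\varepsilon_0/4$-regular. Rescaling to $s_i=1$ contradicts Proposition 3. ∎

Theorem C(1) follows at once from Theorem A and Proposition 3.

## 5. Arbitrary curvature: proof of Theorem B

Let $n\ge3$ and $r=1$. Constants depend only on $n,A,\Lambda$ unless indicated. Let $\varepsilon$ be given by Theorem A for $v=v(n,A)$ and $\eta=\frac12$.

### 5.1. A finite set of centers

Consider all balls $B(y,t)$ with $y\in B(p,1)$, $t\le1$ and $\nu(B(y,t))\ge\varepsilon$. Select disjoint ones successively, each time choosing one whose radius is at most twice the infimum of the available radii. The process stops after at most $\Lambda/\varepsilon$ steps. Let $S_0$ be the set of selected centers. Each ball of the family meets a selected ball of at most twice its radius, so its center and radius satisfy $d(y,S_0)<3t$.

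Put $w=1/(\#S_0+1)$. For some $a\in\{0,w,\dots,1-w\}$, the annulus $\{a<d(p,\cdot)<a+w\}$ misses $S_0$. Define
$$S=\{p\}\cup\{z\in S_0:d(p,z)\le a\},\qquad b=d(\cdot,S),\qquad O=\{0<b<w/2\}.$$
Then $k:=\#S\le1+\Lambda/\varepsilon$. Each $y\in O$ lies in $B(p,1)$ and has $b(y)\le d(y,S_0)$. Hence $\nu(B(y,b(y)/3))<\varepsilon$. By Theorem A,
$$\text{every } y\in O\text{ is }\sigma b(y)\text{-regular},\qquad\sigma=\varepsilon/6. \tag{6}$$

The metric $b^{-2}g$ is complete on $M\setminus S$. Let $W_L(y)$ denote its balls, and let $\tilde\mu=b^{-n}\mu$ be its volume. The function $\log b$ is $1$-Lipschitz for this metric. By (6) and a covering argument,
$$c(L)\le\tilde\mu(W_L(y))\le C(L)\qquad\text{if } W_{L+1}(y)\subset O. \tag{7}$$

Let $\mathcal T_L(y)$ be the set of Lipschitz functions $0\le\psi\le1$ supported in $W_L(y)$ with $b|\nabla\psi|\le L$. Define the scale-invariant *defect*
$$\mathcal D(\psi)=\int b^{1-n}\langle\nabla b,\nabla\psi\rangle\,d\mu .$$
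If $\mathrm{Ric}\ge0$, Laplacian comparison would give $\mathcal D(\psi)\ge0$.

Put $C_0=2\cdot4^n\omega_n$. Call $y$ a **$\delta$-neck point** if the component $N$ of $\{\delta b(y)<b<10b(y)\}$ containing $y$ satisfies
$$|N\cap\{b<t\}|\le C_0t^n\qquad\text{for }\delta b(y)\le t\le10b(y).$$

### 5.2. Small defect forces a neck

**Lemma 4.**

**(a)** For all $L,\eta>0$ there are $L',\varepsilon'>0$ such that, if $W_{L'}(y)\subset O$ and $\nu(W_{L'}(y))\le\varepsilon'$, then $\mathcal D\ge-\eta$ on $\mathcal T_L(y)$.

**(b)** For every $\delta\in(0,1)$ there are $L\in\mathbb N$ and $c_0>0$ such that, if $W_L(y)\subset O$, $\nu(W_L(y))\le c_0$ and $\mathcal D\le c_0$ on $\mathcal T_L(y)$, then $y$ is a $\delta$-neck point.

*Proof.* For either part, suppose there is a sequence of counterexamples. Rescale so that $b(y)=1$, omit the index $i$, and write $W_L=W_L(y)$. For each fixed $L$ we eventually have $W_L\subset O$, and $\nu(W_L)\to0$.

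By (6), Proposition 1 applies on $U=W_{L_i}$ with $L_i\to\infty$ slowly and $\eta_i\to0$. Below, $o(1)$ refers to $i\to\infty$ with all other parameters fixed.

**Step 1: Laplacian comparison.** For $t>0$ put $\tilde b=t+d_h(\cdot,U\cap\{b=t\})$. Let $z\in W_L$ and $t<e^{-L}/2$. Apply Proposition 1(c) to a shortest geodesic from $z$ toward $S$, stopped at level $t$. This gives $b\le\tilde b\le b+o(1)$ on $W_L$.

Curves from $z$ of $g_h$-length at most $b(z)-t/2$ stay in a fixed $W_{L'}$. So the distance defining $\tilde b(z)$ is realized by a geodesic, and Laplacian comparison applies.

Now let $t=t_i\to0$ slowly, and put $f=\tilde b^2/2$. On each $W_L$ we obtain
$$\tilde b-b\to0\text{ uniformly},\qquad|\nabla\tilde b|_h=1\text{ a.e.},\qquad\Delta_hf\le n+\epsilon_i,$$
with $\epsilon_i\to0$. Thus there is a measure $\kappa\ge0$ such that, for compactly supported Lipschitz $\zeta$,
$$\int\zeta\,d\kappa=(n+\epsilon_i)\int\zeta\,d\mu_h+\int\langle\nabla f,\nabla\zeta\rangle\,d\mu. \tag{8}$$
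Testing with a cutoff shows that $\kappa(W_L)$ is bounded.

Put $f_0=b^2/2$. Testing (8) with $\zeta(f-f_0)$ gives $\int\zeta\langle\nabla f,\nabla(f-f_0)\rangle\,d\mu\to0$. Also $|\nabla f|^2-|\nabla f_0|^2=\tilde b^2e^{2h}-b^2\to0$ in $L^1(W_L)$. Together these give $\nabla(f-f_0)\to0$ in $L^2(W_L)$. Therefore, uniformly for $\psi\in\mathcal T_L(y)$,
$$\mathcal D(\psi)=\int\big(\langle\nabla f_0,\nabla(b^{-n}\psi)\rangle+nb^{-n}\psi\big)\,d\mu=\int b^{-n}\psi\,d\kappa+o(1).$$
This proves (a). In case (b), it shows that $\kappa(W_L)\to0$ for every $L$.

In Steps 2–4, gradients, Hessians and integrals refer to $(g_h,\mu_h)$.

**Step 2: a Hessian estimate.** We follow Cheeger and Colding [CC]. Cover $W_L$ by boundedly many $g_h$-balls $B$ of radius $\varrho=e^{-L}/100$ centered in $W_L$. By Lemma 2 with $R=20\varrho$, the tools in (F2) are available on $4B$.

Solve $\Delta_h\hat f=n$ on $4B$ with $\hat f-f\in H_0^1(4B)$. The local Sobolev inequality gives $|\hat f|\le C(L)$. Testing (8) with $f-\hat f$ and using $\kappa\to0$, we get $\hat f-f\to0$ in $H^1(4B)$. Since $|\nabla f|^2=2f$, it follows that $|\nabla\hat f|^2-2\hat f\to0$ in $L^1$.

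Put $q=2n\eta_i$ and $\vartheta=\operatorname{tr}\mathrm{Hess}\,\hat f-n$. The weighted Bochner formula gives
$$\tfrac12\Delta_h(|\nabla\hat f|^2-2\hat f)\ge|\mathrm{Hess}\,\hat f-g_h|^2+2\vartheta+\vartheta^2/q-\eta_i|\nabla\hat f|^2 .$$
Here $2\vartheta+\vartheta^2/q\ge-q$. Integrating against a cutoff with bounded Laplacian yields
$$\int_{2B}\big(|\mathrm{Hess}\,\hat f-g_h|^2+|\nabla(\hat f-f)|^2\big)\to0. \tag{9}$$

**Step 3: the law of cosines.** Put $\rho=d_h(y,\cdot)$ and $E=1+\tilde b-\rho$. For fixed $L$ and $t>0$, let $Z=W_L\cap\{E>t\}$.

For large $i$, an almost minimizing curve from $y$ to $z\in Z$ has length less than $1+b(z)-t/2$. It therefore stays in $\{b>t/4\}$, and hence in a fixed $W_{L'}$. So minimizing geodesics from $y$ to points of $Z$ exist, and their union $Z^*$ lies in $W_{L'}$.

Comparison along these geodesics, together with (6) at $y$, gives
$$\Delta_h\rho\le\frac{n-1+o(1)}{\rho}\ \text{ on } Z\setminus\{y\},\qquad|Z\cap\{b<R\}|\le\tfrac32\omega_n(1+R)^n+o(1). \tag{10}$$

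For almost every $z\in Z^*$, let $z_\lambda$ be the point at distance $\lambda\rho(z)$ from $y$ on the geodesic to $z$. By Jacobian comparison, the map $z\mapsto z_\lambda$ pushes $\mu_h|_{Z^*}$ forward to a measure at most $C\lambda^{-n-1}\mu_h|_{Z^*}$.

Consider the bounded function $Q=\langle\nabla f,\nabla\rho\rangle-\rho$. If $\lambda$ is close to $1$, each segment from $z_\lambda$ to $z$ lies in one of the balls $2B$ of Step 2, applied to $W_{L'}$. Along this segment, the derivative of $\langle\nabla\hat f,\nabla\rho\rangle-\rho$ is bounded by $|\mathrm{Hess}\,\hat f-g_h|$. So (9) and the push-forward bound give
$$Q(z)-Q(z_\lambda)\to0\quad\text{in } L^1(Z^*).$$
Iteration extends this to every $\lambda\in(0,1)$.

For almost every $z$ we have $\int_0^1Q(z_\lambda)\,d\lambda=(f(z)-f(y))/\rho-\rho/2$, and $f(y)\to\frac12$. Where $E\le\frac12$ we have $\rho\ge\frac12$. Integrating in $\lambda$, we obtain on $Z\cap\{E\le\frac12\}$, with errors in $L^1$,
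$$\langle\nabla\tilde b,\nabla\rho\rangle=\frac{\tilde b^2+\rho^2-1}{2\tilde b\rho}+o(1),\qquad\text{hence}\qquad|\nabla E|^2=\frac{E(2-E)}{\tilde b\rho}+o(1). \tag{11}$$

**Step 4: the set where $E$ is small has small measure.** Since $\kappa\to0$, we have $\Delta_h\tilde b=(n-1)/\tilde b+o(1)$ in total variation. By (10) and (11), on $W_L\cap\{t<E<\frac12\}$,
$$\Delta_hE\ge\frac{(n-1)(1-E)}{\tilde b\rho}-o(1)\ge\Big(\frac1E-1\Big)|\nabla E|^2-o(1). \tag{12}$$
The errors are measures whose mass tends to zero. The second inequality uses $n\ge3$ and the identity $\frac{2(1-E)}{E(2-E)}=\frac1E-\frac1{2-E}$.

Let $\Gamma(s)=1/(s\log(1/s))$, so that $\Gamma'+\Gamma/s=\Gamma^2$. For $t<\frac18$, let $\chi$ be the piecewise linear function that vanishes outside $[t,\frac12]$ and equals $1$ on $[2t,\frac14]$. Let $\zeta$ be a cutoff supported in $W_L$ and equal to $1$ on $W_{L-1}$. Testing (12) with $\zeta^2\chi(E)\Gamma(E)$ gives
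$$\int\zeta^2\big(\chi(\Gamma^2-\Gamma)+\chi'\Gamma\big)|\nabla E|^2\le2\int\zeta\chi\Gamma\,|\nabla\zeta||\nabla E|+o(1).$$
Now $\chi'\Gamma\ge-C$, $\Gamma\le\Gamma^2/4+1$ and $|\nabla E|\le2$. Absorbing terms gives
$$\int\zeta^2\chi\Gamma^2|\nabla E|^2\le C(L)+o(1),$$
where $C(L)$ does not depend on $t$.

Let $\bar E$ be $E$ truncated to $[2t,\frac14]$. We have shown that $\log\log(1/\bar E)$ has Dirichlet integral at most $C(L)+o(1)$ on $W_{L-1}$. It equals $\log\log4$ on $B(y,\sigma)$. Chaining the Poincaré inequalities (6) bounds its $L^2(W_{L-2},\mu)$ norm independently of $t$, for large $i$. Since $L$ is arbitrary,
$$\lim_{t\to0}\limsup_{i\to\infty}|W_L\cap\{E\le2t\}|=0\qquad\text{for every } L .$$

**Step 5: conclusion.** Combining this with (10), we have for all $L$ and $R$
$$\limsup_{i\to\infty}|W_L\cap\{b<R\}|\le\tfrac32\omega_n(1+R)^n. \tag{13}$$

Let $N$ be the component of $\{\delta<b<10\}$ containing $y$. If $N\not\subset W_L$, then $W_{L+1}\cap\{b<30\}$ contains at least $L/2-1$ disjoint sets $W_1(z)$ with $z\in N$. Each has volume at least $c\delta^n$. By (13), $N\subset W_L$ for a fixed $L$ and all large $i$.

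For fixed $t\le1$, the same argument applies after rescaling at the point of level $t$ on a shortest geodesic from $y$ to $S$. Together with (13), this gives
$$\limsup_{i\to\infty}|N\cap\{b<t\}|\le\tfrac32\omega_n(2t)^n\qquad\text{for every } t>0 .$$
Using finitely many dyadic values of $t$, we see that $y$ is a $\delta$-neck point for large $i$. This is a contradiction. ∎

### 5.3. Counting necks

**Lemma 5.** There are $\delta,C>0$ such that, whenever $20s<w/2$, the set of $\delta$-neck points with $s\le b<3s$ has volume at most $Cs^n$.

*Proof.* Rescale so that $s=1$. Fix an integer $m>1+\Lambda/\varepsilon+C(n)A^{n/2}\Lambda$, with $C(n)$ from (F5). Suppose that $m$ distinct components $N_1,\dots,N_m$ of $\{3\delta<b<10\}$ contain such neck points. Each has volume at most $10^nC_0$, so it suffices to reach a contradiction for small $\delta$.

The set $\Omega=\{b<10\}$ has at most $k$ components. The functions
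$$\varphi_a=1_{N_a}\min\big(1,\tfrac{b}{3\delta}-1\big)$$
are locally Lipschitz on $\Omega$. They satisfy $\int|\nabla\varphi_a|^2\le\beta$, where $\beta=C\delta^{n-2}$.

Put $\varrho=\sigma/20$ and $\Omega_0=\{x:d(x,\{b\ge1\})>\varrho\}$. Then $\{b\le\frac12\}\subset\Omega_0\subset\{b<1\}$. Assume $6\delta<\frac12$. For $c\in\mathbb R^m$, let
$$f=\sum_ac_a\varphi_a+u,\qquad u\in H^1_0(\Omega_0),$$
be harmonic in $\Omega_0$. It depends linearly on $c$.

If $\int_\Omega|\nabla f|^2=0$, then $f$ is locally constant on $\Omega$, and its values determine $c$. So this quadratic form in $c$ is positive definite on a subspace of dimension at least $m-k$. Take $c$ in that subspace, normalized by $\int_\Omega|\nabla f|^2=1$.

**Half of the energy lies on a small set.** Define
$$\Phi(t)=\operatorname{dist}(t,\{0,c_1,\dots,c_m\}),\qquad\tau=\frac1{4(m+1)\sqrt{m\beta}},\qquad Z=\{\Phi(f)\ge\tau\}.$$
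The function $\Phi(f)$ vanishes outside $\Omega_0$. The Sobolev inequality therefore gives $|Z|\le(A/\tau^2)^{n/(n-2)}$.

Let $\Theta(t)=\int_0^t1_{\{\Phi<\tau\}}$, so that $|\Theta|\le2(m+1)\tau$. The function $\Theta(f)-\sum_a\Theta(c_a)\varphi_a$ belongs to $H_0^1(\Omega_0)$. By harmonicity, and because the $N_a$ are disjoint,
$$\int_{\Omega\setminus Z}|\nabla f|^2=\sum_a\Theta(c_a)\int\langle\nabla f,\nabla\varphi_a\rangle\le2(m+1)\tau\sqrt{m\beta}=\tfrac12 .$$
Hence $\int_Z|\nabla f|^2\ge\frac12$.

**The set $Z$ stays away from $\partial\Omega_0$.** Let $x\in\Omega_0$ with $d(x,\{b\ge1\})\le2\varrho$. On $\Omega\cap\{b>\frac12\}$ we have $\nabla u=\nabla f$, and $|u|$ is subharmonic there. Moreover, $u$ vanishes on a ball of radius $\varrho$ inside $B(x,3\varrho)$.

By (6), $\int_{B(x,3\varrho)}u^2\le C$. The mean value inequality, a consequence of $\mathrm{Sob}(A)$, gives $\Phi(f(x))\le|u(x)|\le C$. Since $\tau\to\infty$ as $\delta\to0$, we have $x\notin Z$ for small $\delta$.

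**The index bound.** Choose a cutoff $\chi$, independent of $c$ and compactly supported in $\Omega_0$, with $|\nabla\chi|\le C$ and $\chi=1$ where $d(\cdot,\{b\ge1\})\ge2\varrho$. Put $\alpha=\chi\,df$. Since $f$ is harmonic on the support of $\chi$, Bochner's formula gives
$$\int|\nabla\alpha|^2\le\int\big(|d\alpha|^2+|d^*\alpha|^2+V|\alpha|^2\big)\le C+\int V|\alpha|^2 .$$
On the other hand, the Kato, Sobolev and Hölder inequalities give
$$A\int|\nabla\alpha|^2\ge|Z|^{-2/n}\int_Z|\alpha|^2\ge\tfrac12(\tau^2/A)^{2/(n-2)} .$$
The right side tends to infinity as $\delta\to0$, uniformly in $c$. So for small $\delta$ we have $\int|\nabla\alpha|^2<2\int V|\alpha|^2$ on a space of forms of dimension at least $m-k$. This contradicts (F5). ∎

### 5.4. Summing over scales

Fix $\delta$ from Lemma 5, and then $L,c_0$ from Lemma 4(b). For $j\in\mathbb Z$ put
$$a_j=\tilde\mu\{j\le\log b<j+1\}.$$
We only use levels $j\le\log w-C$, with $C$ so large that all sets below lie in $O$.

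Every point of shell $j+1$ is within distance $\frac32$, in the metric $b^{-2}g$, of a point with $\log b=j+\frac12$. So (7) gives
$$a_{j+1}\le Ca_j. \tag{14}$$

Take integers $\ell$ and $T\ge1$, and set
$$t_1=\ell+5,\qquad t_2=t_1+2L+T,\qquad I=\{t_1+L,\dots,t_2-L-1\},\qquad \mathcal A=\sum_{j\in I}a_j .$$
The constants below do not depend on $\ell$ or $T$. By (14), $\sum_{j=\ell}^{t_2+5}a_j\le C(a_\ell+\mathcal A)$.

Let $\Psi$ be the piecewise linear function of $\log b$ that equals $1$ on $[t_1,t_2]$ and vanishes outside $[t_1-1,t_2+1]$. Then
$$\mathcal D(\Psi)=a_{t_1-1}-a_{t_2}\le Ca_\ell. \tag{15}$$

Choose a maximal disjoint family of balls $W_L(y)$ centered at points that are not $\delta$-neck points and have $\lfloor\log b\rfloor\in I$. Let $m$ be their number. By (7) and Lemma 5,
$$\mathcal A\le C(m+T). \tag{16}$$
At most $\Lambda/c_0$ of these balls have $\nu$-measure greater than $c_0$. By Lemma 4(b), each of the others carries some $\psi_y\in\mathcal T_L(y)$ with $\mathcal D(\psi_y)>c_0$.

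The function $\Psi'=\Psi-\sum\psi_y$ takes values in $[0,1]$ and satisfies $b|\nabla\Psi'|\le L+1$. Take a maximal $1$-separated set $\{z\}$ in $\operatorname{supp}\Psi$ for the metric $b^{-2}g$. A partition of unity splits $\Psi'$ into at most $C(a_\ell+\mathcal A)$ pieces, each in some $\mathcal T_{L_1}(z)$, where $L_1=L+C$.

Apply Lemma 4(a) with $L_1$ and a small $\eta$. The balls $W_{L'}(z)$ have overlap at most $C(\eta)$, so all but $C(\eta)$ of the pieces have defect at least $-\eta$. Every piece has defect at least $-C$ by (7). Thus
$$\mathcal D(\Psi)\ge c_0m-C\eta(a_\ell+\mathcal A)-C(\eta), \tag{17}$$
where the constant multiplying $\eta$ does not depend on $\eta$.

Combine (15)–(17), and fix $\eta$ small enough to absorb the term $\eta\mathcal A$. We obtain $\mathcal A\le C_2(a_\ell+T)$. Now fix $T=\lceil2C_2\rceil$. Then for some $j$ with $\ell<j\le\ell+L+T+5$,
$$a_j\le\tfrac12a_\ell+C_2 .$$

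Since $M$ is smooth, $a_\ell\to n\omega_nk$ as $\ell\to-\infty$. Iterating from a very negative level, and using (14) between the selected levels, gives $a_j\le C$ for all $j\le\log w-C$. Hence
$$|B(p,s)|\le|\{b<s\}|\le Cs^n\qquad\text{for } s\le c(n,A,\Lambda).$$

The same bound holds at every center in $B(p,1)$, by applying the result with $r=\frac12$. Together with the lower volume bound, it bounds the cardinality of a maximal separated set of fixed small mesh in $B(p,1)$: the adjacency graph has bounded degree and bounded diameter. This extends the estimate to $s\le1$ and proves Theorem B. ∎

## 6. Limits and corollaries

**Proof of Theorem C(2).** By Theorem B, the $M_i$ are uniformly Ahlfors $n$-regular at scales up to $\frac12$. A subsequence converges to some $(X,d,m)$ with $m$ comparable to $\mathcal H^n$, and $\nu_i$ converges weakly to a locally finite measure $\nu_\infty$.

Let $x$ be a point that is not an atom of $\nu_\infty$. Any tangent $\lim(X,d/r_j,m/r_j^n,x)$ is a limit of rescaled manifolds satisfying the hypotheses of part (1). So it is $\mathrm{RCD}(0,n)$ and its measure is $\mathcal H^n$.

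*Rectifiability.* Let $x_i\to x$. After one sufficiently large rescaling, Theorem A, Proposition 1 with $\eta=\frac1{2n}$, and Lemma 2 apply on $B(x_i,3)$. A subsequence of the $\hat M_i$ converges to an $\mathrm{RCD}(-C,n+1)$ space $(\hat X,\hat d,\hat m)$. For $y,z$ in a fixed small ball about $x_i$, and $s=d(y,z)$, inequality (3) gives
$$s\le d_h(y,z)\le Cs\Big(s^{-n}\int_{B(y,4s)}e^{2nh}\,d\mu\Big)^{1/(2n)}\le Cs^{1/2}.$$
So the identity maps subconverge to an embedding $\iota$ of a neighborhood of $x$ into $\hat X$, with $\iota_*m\le\hat m$.

The maximal function of a weak limit of the measures $e^{2nh}\mu$ is finite $m$-almost everywhere. By the displayed inequality, $\iota$ is bi-Lipschitz on each of its sublevel sets. By (F4), almost all of the neighborhood is covered by sets bi-Lipschitz to subsets of $\mathbb R^k$, on which $m\ll\mathcal H^k$. Ahlfors regularity forces $k=n$ for every piece of positive measure. Hence $X$ is $n$-rectifiable.

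*The measure.* By Kirchheim's density theorem [Ki], $m=\theta\mathcal H^n$ with $\theta(x)=\lim_{r\to0}m(B(x,r))/(\omega_nr^n)$ almost everywhere. By the theorems of Egorov and Lusin, almost every $x$ is a density point of a set on which this limit is uniform and $\theta$ is continuous.

At such a point, every tangent measure gives mass $\theta(x)\omega_nr^n$ to every ball of radius $r$. But the tangent is a rectifiable space with measure $\mathcal H^n$, so $\theta(x)=1$. Volume rigidity for $\mathrm{RCD}(0,n)$ spaces [DG] then shows that the tangent is $\mathbb R^n$. ∎

**Proof of Corollary D.** The volume bounds follow from Theorem B.

Suppose $M$ has at least two ends. Take a function with compactly supported gradient that equals $1$ along one end and $0$ along another. Then $\inf_c\int_{B(o,R)}|f-c|^2$ grows like $R^n$, while the energy is bounded. The Poincaré inequality fails, and therefore so does (2) [SC].

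Suppose $M$ has one end. By Theorem A and smoothness on compact sets, doubling and the Poincaré inequality hold uniformly on the remote balls $B(x,s)$, $s\le c\,d(o,x)$. We use a criterion of Grigor'yan and Saloff-Coste [GS, Section 5]. Given these facts and our volume bounds, (2) holds provided annuli are relatively connected. That is, for some $K$ and all large $R$, any two points at distance $R$ from $o$ must lie in the same component of $\{R/K<d(o,\cdot)<KR\}$.

Fix $K\ge4$, and suppose that this fails for points $x,y$ at arbitrarily large radii $R$. Let $N$ be the component containing $x$. On $B(o,KR)$ put
$$\varphi=1_N\min\big(1,\,Kd(o,\cdot)/R-1\big).$$
Then $d\varphi$ extends by zero to a closed compactly supported form $\alpha$. It vanishes on $B(o,R/K)$, and $\int|\alpha|^2\le C(R/K)^{n-2}$.

Under our hypotheses $H^1_c(M)$ is finite dimensional [C1]. Its image in $H^1(M)$ is therefore detected by finitely many loops, so $\alpha$ is exact for large $R$. Since $M$ has one end, $\alpha=d\psi$ with $\psi$ compactly supported. The values of $\psi$ on $B(x,R/2)$ and $B(y,R/2)$ differ by $1$. The Sobolev inequality gives $R^{n-2}\le C(R/K)^{n-2}$, which is false for large $K$. ∎

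**Proof of Corollary E.** It suffices to treat finite $r$. We use classical facts on BIC surfaces from [Re]. Write the metric as $e^{2u}g_0$ with $g_0$ smooth, and fix $p$.

Mollifying $u$ near $\overline{B(p,r)}$ gives smooth metrics $g_j$, which we extend to complete metrics. On this region their distances converge locally uniformly and their area densities converge in $L^1$. The positive and negative parts of their curvature are bounded by measures converging weakly to $\omega^+$ and $\omega^-$.

The area density $\lim_{s\to0}|B(x,s)|/s^2$ equals $(2\pi-\omega(\{x\}))/2$. Hence $\omega^+(\{x\})\le2\pi-2v$. Each point therefore has a disc neighborhood in which $g_j$ has positive curvature at most $2\pi-v$ for large $j$. In that disc, Alexandrov's isoperimetric inequality gives $\text{length}^2\ge2v\cdot\text{area}$.

It follows that $g_j$-balls have area at least $vs^2/2$ for all $s$ below a radius independent of $j$. For larger $s$ the same bound follows from convergence. So, for small $\varepsilon(v)$ and large $j$, Theorem A applies to $g_j$ with constant $v/2$ and radius $r/5$.

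The volume bound passes to the limit. The Dirichlet integral is conformally invariant, so the Poincaré inequality also passes to the limit for Lipschitz functions, with dilation factor $3$. By [BGM, Proposition 3.5] this integral is the Cheeger energy, and Lipschitz functions are dense in its domain. Its intrinsic distance is $d$ by [BGM, Theorem 3.2]. Sturm's theorem [St] now gives (2). ∎
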